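\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bbR{{\mathbb R}}

\begin{document}

\title[Uniform restriction to simple curves]{A short proof of the uniform Fourier restriction estimate for simple curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Oberlin's uniform restriction estimate for simple curves in $\bbR^d$. It uses only the positivity of the torsion, and one further step yields the optimal range of exponents.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$ and an interval $(a,b)$, bounded or not. Take a real function $\phi\in C^d(a,b)$ with $\omega=\phi^{(d)}>0$, and consider the {\it simple} curve
\[
\gamma(t)=\Big(t,\frac{t^2}{2},\dots,\frac{t^{d-1}}{(d-1)!},\phi(t)\Big).
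\]
Affine arclength on $\gamma$ is $d\lambda=\omega(t)^{2/(d^2+d)}\,dt$, and we put
\[
\widehat{f\,d\lambda}(x)=\int_a^b e^{-2\pi i x\cdot\gamma(t)}f(t)\,d\lambda(t).
\]
Our aim is a short proof of the following estimate, whose constant depends neither on $\phi$ nor on $(a,b)$.

\begin{theorem}\label{main}
For $1\leq p<d+2$ and $\frac1p+\frac{d(d+1)}{2}\frac1q=1$,
\begin{equation}\label{ext}
\|\widehat{f\,d\lambda}\|_q\leq C(p,d)\,\|f\|_{L^p(\lambda)}.
\end{equation}
\end{theorem}

\noindent The case $d=2$ is due to Sj\"olin \cite{S}. For general $d$, Oberlin \cite{O} proved \eqref{ext} under the stronger hypothesis that $\phi\in C^{d+2}$ and $\phi,\phi',\dots,\phi^{(d+2)}$ are all positive. His proof decomposes $(a,b)$ according to the dyadic size of $\omega$ and compares the pieces by convexity. It also needs a sublevel set estimate, a lemma on convex hulls of permutations, and a restriction criterion from an earlier paper. We replace all of this by one pointwise bound for a Jacobian, Lemma \ref{jac} below. That bound suggests a change of variable which removes the curve from the problem and leaves $d-1$ fractional integrations on the line.

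A further step, not needed for Theorem \ref{main}, enlarges the range of $p$.

\begin{theorem}\label{full}
The estimate \eqref{ext} holds whenever $1\leq p<\frac{d^2+d+2}{2}$ and $\frac1p+\frac{d(d+1)}{2}\frac1q=1$.
\end{theorem}

\noindent This is the range obtained by Drury \cite{D} for the moment curve, where it is optimal \cite{ACK}. For simple curves with $d\geq3$, uniform estimates in this range were known under extra conditions: a mean value inequality for a monotone $\omega$ \cite{BOS}, essentially constant $\omega$ \cite{CFW}, polynomial $\phi$ of bounded degree \cite{Sto}, or analytic $\phi$ of bounded frequency \cite{DS}. Theorem \ref{full} answers the question, raised in \cite{BOS}, of whether the first of these conditions can be dropped. We know of no earlier proof of it or of Lemma \ref{jac}.

Several of the ideas used here are borrowed. Applying the Hausdorff--Young inequality to a $d$-fold product goes back to Prestini \cite{P} and Christ \cite{Ch}, and for $d=2$ the argument of \S2 is the classical planar one; compare \cite{S}. The Jacobian is written as an integral of $\omega$ against a positive kernel in \cite{BOS}. The closest precursor of Lemma \ref{jac} is \cite[Lemma 2.1]{O}, together with the use of geometric means in that paper. Lemma \ref{inj} is well known (see \cite{DM}), and we prove it for completeness. Theorem \ref{full} uses the broad--narrow inequality of Bourgain and Guth \cite{BG}, applied to curves by Ham and Lee \cite{HL}, with a partition into pieces of equal mass as in Christ and Kiselev \cite{CK}.

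We deduce Theorem \ref{main} from two lemmas in \S2 and prove the lemmas in \S3. Theorem \ref{full} is proved in \S4. Implied constants depend only on $p$ and $d$.

\section{Proof of Theorem \ref{main}}

On $\Omega=\{a<t_1<\dots<t_d<b\}$ define
\[
\Phi(t)=\gamma(t_1)+\dots+\gamma(t_d),\qquad
J(t)=\det\big(\gamma'(t_1),\dots,\gamma'(t_d)\big).
\]
Put $w=\omega^{2/(d^2+d)}$ and $v=\omega^{2/(d^2-d)}$, and let $\sigma$ be a primitive of $v$.

\begin{lemma}\label{jac}
For $t\in\Omega$,
\[
J(t)\geq c(d)\prod_{i=1}^{d-1}\big(\sigma(t_{i+1})-\sigma(t_i)\big)^{d/2},\qquad c(d)>0.
\]
\end{lemma}

\begin{lemma}\label{inj}
The map $\Phi$ is one-to-one on $\Omega$.
\end{lemma}

The case $p=1$ of \eqref{ext} is trivial, and by density it is enough to treat functions with compact support in $(a,b)$. For the moment we allow any $p$ with $1<p<(d^2+d+2)/2$, so that $q>(d^2+d+2)/2\geq 2d$. Let $r\in(1,2)$ be the exponent conjugate to $q/d$, and set
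\[
P=\frac pr,\qquad \theta=\frac{d(r-1)}2=\frac{d^2}{2(q-d)}.
\]
Since $1-\frac1p=\frac{d(d+1)}{2q}$ and $\frac1r-\frac1p=\frac{d(d-1)}{2q}$, we have
\begin{equation}\label{exps}
w^{p-1}=\omega^{p/q}=v^{P-1},\qquad 1-\frac1P=\frac{(d-1)\theta}{d}.
\end{equation}

Given $f_1,\dots,f_d$, let
\[
M(f_1,\dots,f_d)(x)=\int_\Omega e^{-2\pi i x\cdot\Phi(t)}\prod_{i=1}^d f_i(t_i)w(t_i)\,dt.
\]
By the two lemmas, this is the Fourier transform of the function which equals $J(t)^{-1}\prod f_i(t_i)w(t_i)$ at $\Phi(t)$ and vanishes off $\Phi(\Omega)$. Define $g_i$ on $\bbR$ by
\[
g_i(\sigma(u))\,v(u)=|f_i(u)w(u)|^r\qquad(a<u<b),
\]
with $g_i=0$ off the range of $\sigma$. The Hausdorff--Young inequality, Lemma \ref{jac}, and the substitution $s_i=\sigma(t_i)$ give
\begin{equation}\label{HY}
\begin{aligned}
\|M(f_1,\dots,f_d)\|_{q/d}^r
&\leq\int_\Omega J(t)^{1-r}\prod_{i=1}^d|f_i(t_i)w(t_i)|^r\,dt\\
&\lesssim\int_{\bbR^d}\prod_{i=1}^d g_i(s_i)\prod_{i=1}^{d-1}|s_{i+1}-s_i|^{-\theta}\,ds.
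\end{aligned}
\end{equation}
Moreover, by \eqref{exps},
\begin{equation}\label{norm}
\|g_i\|_P^P=\int_a^b|f_i|^p\,w^p\,v^{1-P}\,du=\|f_i\|_{L^p(\lambda)}^p.
\end{equation}

Now assume $p<d+2$. This is equivalent to $q>(d^2+2d)/2$, and so to $\theta<1$. Take every $f_i$ equal to $f$, and write $g$ for $g_i$. The last integral in \eqref{HY} is then $\|h_d\|_1$, where
\[
h_1=g,\qquad h_{k+1}=g\cdot\big(h_k*|\cdot|^{-\theta}\big).
\]
The Hardy--Littlewood--Sobolev theorem \cite[Ch.~V, Theorem 1]{St} says that convolution with $|\cdot|^{-\theta}$ maps $L^\alpha(\bbR)$ boundedly into $L^\beta(\bbR)$ if $1<\alpha<\beta<\infty$ and $1/\beta=1/\alpha-1+\theta$. Define $P_k$ by $1/P_k=1-(d-k)\theta/d$, so that $P_1=P$ and $P_d=1$. For $1\leq k<d$ the theorem applies with $\alpha=P_k$ and $\beta=d/(k\theta)$. As $1/P_{k+1}=1/P+k\theta/d$, H\"older's inequality gives
\[
\|h_{k+1}\|_{P_{k+1}}\lesssim\|g\|_P\,\|h_k\|_{P_k}.
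\]
Hence $\|h_d\|_1\lesssim\|g\|_P^d=\|f\|_{L^p(\lambda)}^{dr}$, by \eqref{norm}. Since $(\widehat{f\,d\lambda})^d=d!\,M(f,\dots,f)$, the estimate \eqref{ext} follows from \eqref{HY}. \qed

\section{Proofs of lemmas}

\noindent{\bf Proof of Lemma \ref{jac}.}
If $d=2$, then $J(t)=\sigma(t_2)-\sigma(t_1)$, so let $d\geq3$. Write
\[
\Delta_i=t_{i+1}-t_i,\qquad S_i=\sigma(t_{i+1})-\sigma(t_i),\qquad N=d(d-1)/2.
\]
We will show that, for each $k\in\{1,\dots,d-1\}$,
\begin{equation}\label{onegap}
J(t)\gtrsim S_k^N\prod_{i\neq k}\Big(\frac{\Delta_i}{\Delta_k}\Big)^{(d-1)/2}.
\end{equation}
When these $d-1$ inequalities are multiplied the $\Delta$'s cancel, and the lemma results.

Up to a positive constant, $J(t)$ is the Vandermonde determinant of $t_1,\dots,t_d$ times the divided difference of $\phi'$ at these points. The Hermite--Genocchi formula for divided differences (see \cite{B}) therefore gives
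\begin{equation}\label{HG}
J(t)=c_d\prod_{1\leq i\leq j\leq d-1}(t_{j+1}-t_i)\int_\Sigma\omega(\mu_1t_1+\dots+\mu_dt_d)\,d\mu.
\end{equation}
Here $c_d>0$, $\Sigma$ is the simplex $\{\mu_i\geq0,\ \sum\mu_i=1\}$, and $d\mu$ is Lebesgue measure in any $d-1$ of the $\mu_i$.

As coordinates on $\Sigma$ take $u=\sum\mu_it_i$ and the $\mu_i$ with $i\neq k,k+1$. The remaining two are given by
\begin{align*}
\Delta_k\,\mu_k&=t_{k+1}-u-\sum_{i\neq k,k+1}\mu_i(t_{k+1}-t_i),\\
\Delta_k\,\mu_{k+1}&=u-t_k-\sum_{i\neq k,k+1}\mu_i(t_i-t_k),
\end{align*}
and $d\mu=\Delta_k^{-1}\,du\prod_{i\neq k,k+1}d\mu_i$. For $t_k<u<t_{k+1}$ let $\delta(u)=\min(u-t_k,\,t_{k+1}-u)$. Both $\mu_k$ and $\mu_{k+1}$ are nonnegative on the box
\[
0\leq\mu_i\leq\frac{\delta(u)}{d\,(t_{k+1}-t_i)}\quad(i<k),\qquad
0\leq\mu_i\leq\frac{\delta(u)}{d\,(t_i-t_k)}\quad(i>k+1).
\]
Since $\omega>0$, the integral in \eqref{HG} is thus at least
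\[
\frac{d^{\,2-d}}{\Delta_k\prod_{i<k}(t_{k+1}-t_i)\prod_{i>k+1}(t_i-t_k)}\int_{t_k}^{t_{k+1}}\omega\,\delta^{d-2}\,du.
\]
The denominator cancels exactly those factors $t_{j+1}-t_i$ in \eqref{HG} with $i=k$ or $j=k$. For the others we use $t_{j+1}-t_i\geq(\Delta_i\Delta_j)^{1/2}$. Each $\Delta_i$ with $i\neq k$ then receives the exponent $1+(d-3)/2$, so
\[
J(t)\gtrsim\prod_{i\neq k}\Delta_i^{(d-1)/2}\int_{t_k}^{t_{k+1}}\omega\,\delta^{d-2}\,du.
\]
Finally, $v=\omega^{1/N}$ and $N-1=(d-2)(d+1)/2$, so H\"older's inequality gives
\begin{align*}
S_k^N&\leq\Big(\int_{t_k}^{t_{k+1}}\delta^{-2/(d+1)}\,du\Big)^{N-1}\int_{t_k}^{t_{k+1}}\omega\,\delta^{d-2}\,du\\
&\lesssim\Delta_k^{(d-1)(d-2)/2}\int_{t_k}^{t_{k+1}}\omega\,\delta^{d-2}\,du.
\end{align*}
The last two displays yield \eqref{onegap}. \qed

\medskip

\noindent{\bf Proof of Lemma \ref{inj}.}
Suppose $\Phi(t)=\Phi(t^*)$ for distinct $t,t^*\in\Omega$, and let $R(u)=\prod(u-t_i)$. By Newton's identities, the first $d-1$ coordinates of $\Phi(t)$ determine, and are determined by, the coefficients of $u,\dots,u^{d-1}$ in $R$. So the $t_i^*$ are the roots of $R-c$ for some $c\neq0$.

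The $d-1$ zeros of $R'$ separate the $t_i$ and also separate the $t_i^*$. Hence $t_i$ and $t_i^*$ lie in the same component of $\{R'\neq0\}$. For $y$ between $0$ and $c$, it follows that $R-y$ has a root $\tau_i(y)$ between $t_i$ and $t_i^*$. These roots form a smooth path $\tau(y)$ in $\Omega$ from $t$ to $t^*$, with $\tau_i'=1/R'(\tau_i)\neq0$.

Along this path the first $d-1$ coordinates of $\Phi$ are constant, and the last takes equal values at the two ends. By Rolle's theorem, $(\Phi\circ\tau)'$ vanishes somewhere. This is impossible, since $\tau'\neq0$ and $J>0$ by Lemma \ref{jac}. \qed

\section{Proof of Theorem \ref{full}}

The two ranges of $p$ coincide when $d=2$, so let $d\geq3$ and $1<p<(d^2+d+2)/2$. We keep the notation of \S2. The first step is to show that if $f_1,\dots,f_d$ vanish outside disjoint intervals, then
\begin{equation}\label{multi}
\Big\|\prod_{i=1}^d\widehat{f_i\,d\lambda}\Big\|_{q/d}\lesssim\prod_{i=1}^d\|f_i\|_{L^p(\lambda)}.
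\end{equation}

Number the intervals from left to right. The product on the left is then $M(f_1,\dots,f_d)$, and the last integral in \eqref{HY} may be restricted to a set
\[
Z=\{s:\ s_1<z_1<s_2<z_2<\dots<z_{d-1}<s_d\}
\]
with fixed $z_1<\dots<z_{d-1}$. Let $\kappa=1/(d-1)$. By \eqref{exps}, $P>1$ and its conjugate exponent satisfies $\theta P'=d\kappa=1+\kappa$. In view of H\"older's inequality and \eqref{norm}, the estimate \eqref{multi} will follow from
\begin{equation}\label{beta}
\int_Z\prod_{i=1}^{d-1}(s_{i+1}-s_i)^{-1-\kappa}\,ds\leq C(d).
\end{equation}
Integration in $s_1$ and $s_d$ turns the first and last factors into $(d-1)(s_2-z_1)^{-\kappa}$ and $(d-1)(z_{d-1}-s_{d-1})^{-\kappa}$. For $2\leq i\leq d-2$ we use
\[
(s_{i+1}-s_i)^{-1-\kappa}\leq(z_i-s_i)^{-(d-i)\kappa}(s_{i+1}-z_i)^{-i\kappa}.
\]
The integral in \eqref{beta} is therefore at most
\[
(d-1)^2\prod_{i=2}^{d-1}\int_{z_{i-1}}^{z_i}(s-z_{i-1})^{-(i-1)\kappa}(z_i-s)^{-(d-i)\kappa}\,ds.
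\]
In each factor, $(i-1)\kappa$ and $(d-i)\kappa$ are positive and have sum $1$. So the factor is a convergent beta integral independent of the $z$'s. This proves \eqref{beta} and \eqref{multi}.

Next fix a compact interval $I\subset(a,b)$ and a ball $B\subset\bbR^d$. Let $A$ be the least constant such that
\[
\|\widehat{f\,d\lambda}\|_{L^q(B)}\leq A\,\|f\|_{L^p(\lambda)}
\]
for all $f$ supported in $I$. It is finite by H\"older's inequality. Given such an $f$ of norm $1$ and an integer $n\geq d$, cut $I$ into $n$ intervals, each carrying mass $1/n$ for the measure $|f|^p\,d\lambda$. Let $f_1,\dots,f_n$ be the corresponding pieces of $f$, and put $F_k=|\widehat{f_k\,d\lambda}|$.

At any point, each of the $d-1$ largest $F_k$ is at most $(\sum F_k^q)^{1/q}$, and each of the rest is at most the geometric mean of the $d$ largest. Thus
\[
|\widehat{f\,d\lambda}|\leq(d-1)\Big(\sum_{k=1}^nF_k^q\Big)^{1/q}+n\sum_{k_1<\dots<k_d}(F_{k_1}\cdots F_{k_d})^{1/d}.
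\]
Take norms in $L^q(B)$, using the definition of $A$ for the first term and \eqref{multi} for the second. The supremum over $f$ gives
\[
A\leq(d-1)\,n^{1/q-1/p}A+C(n,p,d).
\]
Since $q>(d^2+d+2)/2>p$, we can choose $n=n(p,d)$ with $(d-1)\,n^{1/q-1/p}\leq1/2$. Then $A\leq2\,C(n,p,d)$. This bound is independent of $I$ and $B$, and \eqref{ext} follows. \qed

\end{document}
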